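# ADAPTIVE CONFIDENCE BALLS IN REGRESSION WITH A COMPLETELY UNKNOWN DESIGN

Claude

*Autonomous unpublished manuscript*

We determine, up to constants, the optimal radius of honest adaptive confidence balls for a Hölder regression function when nothing is assumed about the distribution of the $d$-dimensional covariate. If the largest model has smoothness $\beta\ge d/4$, then the known-design rate is attained. If $\beta<d/4$, then two further rates appear, one with a logarithmic factor, and for $\beta<d/8$ adaptation continues beyond smoothness $2\beta$. We also find the optimal diameter of confidence sets whose membership can be decided from the data alone.

**1. Introduction.** Let $(X_1,Y_1),\dots,(X_n,Y_n)$ be independent copies of a pair $(X,Y)$, where $X$ has distribution $P$ on $[0,1]^d$ and
$$Y=f(X)+\varepsilon,\qquad \mathrm E(\varepsilon|X)=0,\qquad \mathrm E(\varepsilon^2|X)\le\sigma^2 .$$
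Distances are measured by $\|h\|^2=\int h^2\,dP$. Let $H(\beta,L)$ be the set of functions whose partial derivatives of orders $0,\dots,\lceil\beta\rceil-1$ are bounded by $L$, those of the highest order being Hölder with exponent $\beta-\lceil\beta\rceil+1$ and constant $L$. The supermodel $\mathcal P$ consists of all laws with $f\in H(\beta,L)$. The positive numbers $\beta,L,\sigma$ are known, but $P$ is unknown and arbitrary. For $\gamma\ge\beta$ and $M>0$, the submodel $\mathcal P(\gamma,M)$ requires in addition that $f\in H(\gamma,M)$. We write
$$s=\beta/d,\qquad t=\gamma/d .$$
A confidence ball consists of an estimator $\hat f$ and a data-dependent radius $\hat r$. It is honest at level $1-\alpha\in(0,1)$ if
$$\liminf_{n\to\infty}\ \inf_{\mathcal P}\ \Pr(\|f-\hat f\|\le\hat r)\ge1-\alpha. \tag{1.1}$$
We ask how small $\hat r$ can be on the submodels.

Robins and van der Vaart [14] assume that $P$ is known. For ellipsoids, their Proposition 2.1 and Theorem 5.1 give the order
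$$n^{-t/(1+2t)}+n^{-2s/(1+4s)}, \tag{1.2}$$
the sum of an estimation rate and a testing rate. In their Example 1.5 they predict that an unknown design enlarges the radius, and suggest that a completely unknown design should behave like a fixed one. Robins, Li, Tchetgen and van der Vaart [13] and Mukherjee and Sen [11] allow an unknown design with a smooth density. The strongest result we know is due to Aronow and Lopatto [1], who recover the known-design rates for bounded responses and Besov balls when the design density lies between known positive constants.

We remove all assumptions on $P$. The optimal order of the radius is then
$$\rho_n(\gamma)=n^{-\frac{t}{1+2t}}+n^{-\frac{2s}{1+4s}}+n^{-\frac{3s}{2+4s}}+(n\log n)^{-\frac{s(1+2t)}{1+2s}} . \tag{1.3}$$
More precisely, Theorems 4.2 and 6.1 show the following, for every $d$ and $\beta$.

(i) There is a ball that covers with probability at least $1-\alpha$ on $\mathcal P$, for every $n$, and has expected radius $O(\rho_n(\gamma))$ on all submodels simultaneously.

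(ii) The center may be replaced by any independent estimator bounded by $L$. The expected radius then exceeds the loss of that estimator by $O(\rho_n(\gamma))$.

(iii) No honest ball has a radius of smaller order on any one submodel.

A ball bounds the prediction error of $\hat f$, but as a set of functions it depends on $P$. One may ask instead for a set $\hat C$ that is computed from the data alone and contains $f$. Theorems 5.1 and 6.2 show that its optimal $L_2(P)$-diameter is of the order
$$\bar\rho_n(\gamma)=n^{-t/(1+2t)}+n^{-2s/(1+4s)}+n^{-s}. \tag{1.4}$$
The last term is the familiar error of interpolating between $n$ fixed points. Thus the analogy with fixed designs is right for sets, whereas balls can be polynomially smaller.

EXAMPLE 1.1 (Range of adaptation). If $s\ge1/4$, then (1.2), (1.3) and (1.4) are of the same order, and adaptation stops at $t=2s$. For $1/7\le s<1/4$ the radius (1.3) improves up to $t=3s/(2-2s)$. For $s<1/7$ it improves up to $t=1/4$, however small $s$ is, and the fourth term dominates on an interval ending at $1/4$. Table 1 gives some values.

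TABLE 1. *Optimal rates on the submodel*

| $s$ | $t$ | Known design | Ball, unknown design | Set, unknown design |
|---|---|---|---|---|
| $1$ | $\ge2$ | $n^{-2/5}$ | $n^{-2/5}$ | $n^{-2/5}$ |
| $1/6$ | $\ge1/3$ | $n^{-1/5}$ | $n^{-3/16}$ | $n^{-1/6}$ |
| $1/16$ | $1/16$ | $n^{-1/18}$ | $n^{-1/18}$ | $n^{-1/18}$ |
| $1/16$ | $1/8$ | $n^{-1/10}$ | $(n\log n)^{-5/72}$ | $n^{-1/16}$ |
| $1/16$ | $\ge1/4$ | $n^{-1/10}$ | $n^{-1/12}$ | $n^{-1/16}$ |

As in [14], we split the sample and estimate the loss of the center. Section 2 does this for an arbitrary design, and settles the case $s\ge1/4$. For smaller $s$ the bias of the loss estimator must itself be bounded from the data, which is done in Section 3. Section 4 gains the logarithmic factor, Section 5 treats sets, and Section 6 contains the lower bounds. The last two terms of (1.3) have relatives in two-sample testing of discrete distributions [4] and its tolerant version [3], and our lower bounds borrow ideas from these papers.

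**2. Construction of the balls.** Constants that enter the definition of a procedure depend only on $d,\beta,L,\sigma,\alpha$. Constants in bounds over $\mathcal P(\gamma,M)$ may also depend on $\gamma$ and $M$. None depends on $n$ or $P$. We write $\lesssim$ for inequality up to such a constant, $|\cdot|$ for the Euclidean norm of a vector or the size of a set, and $\|\cdot\|_{HS}$ for the Frobenius norm. Measurability of procedures is assumed throughout.

We use a fixed number of independent samples, each of size $n$ or of Poisson size with mean $n$. They can be cut from the data after $n$ is replaced by a small multiple of itself. On the exponentially unlikely event that the observations run out, and for small $n$, we report the radius $2L$. This always covers, because our centers are bounded by $L$.

Put $\Gamma=\max(2\beta,d/4)$. For $\gamma\ge\Gamma$ we have $\rho_n(\gamma)\asymp\rho_n(\Gamma)$, so in the upper bounds we may assume $\gamma\le\Gamma$. Let $\mathcal Q_j$ be the partition of $[0,1]^d$ into $k_j=2^{jd}$ dyadic cubes. Let $V_j$ be the space of functions that are polynomials of degree at most $\Gamma$ on each cube. Its dimension is $Dk_j$ for a constant $D$. Set $V_{-1}=\{0\}$ and $\mathcal Q_{-1}=\mathcal Q_0$. By Taylor's theorem,
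$$e_j(f):=\inf_{h\in V_j}\|f-h\|_\infty\lesssim k_j^{-s}\ \text{ on }\mathcal P,\qquad e_j(f)\lesssim k_j^{-t}\ \text{ on }\mathcal P(\gamma,M). \tag{2.1}$$

2.1. *The center.* The leave-one-out argument in the following lemma is standard; see [10].

LEMMA 2.1. *There is an estimator $\tilde f$, bounded by $L$, such that $\mathrm E\|f-\tilde f\|^2\lesssim n^{-2t/(1+2t)}$ on $\mathcal P(\gamma,M)$, for all $\gamma\in[\beta,\Gamma]$ and $M$.*

PROOF. For $1\le k_j\le n$ let $\hat f_j$ be a least squares estimator in $V_j$, truncated to $[-L,L]$. Consider $n+1$ observations, with hat matrix $H$. If $H_{ii}\le1/2$, then the untruncated fit without observation $i$ has error
$$\Big((Hf-f)_i+\sum_{i'\ne i}H_{ii'}\varepsilon_{i'}\Big)\Big/(1-H_{ii})$$
at $X_i$. Its conditional mean square is at most $4(Hf-f)_i^2+4\sigma^2H_{ii}$. If $H_{ii}>1/2$, then the squared error after truncation is at most $8L^2H_{ii}$. Averaging over $i$ gives $\mathrm E\|f-\hat f_j\|^2\lesssim e_j(f)^2+k_j/n$.

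On a second sample let $T_j$ be the average of $(Y-\hat f_j(X))^2-\varepsilon^2$. The minimizing index $\hat\jmath$ is observable. Given the first sample, $T_j$ has mean $r_j=\|f-\hat f_j\|^2$ and variance $O(r_j/n)$. Since $(x-r/2)_+\le x^2/(2r)$, the variable $Z=\sum_j(|T_j-r_j|-r_j/2)_+$ has mean $O(\log n/n)$. Moreover $r_{\hat\jmath}\le3r_j+4Z$ for every $j$. Take $\tilde f=\hat f_{\hat\jmath}$ and $k_j\asymp n^{1/(1+2t)}$. □

2.2. *Estimating the loss.* Choose $J$ such that
$$k_J\asymp n^{2/(1+4s)}\ \text{ if } s\ge1/4,\qquad k_J\asymp n^{3/(2+4s)}\ \text{ if } s<1/4,$$
and put $\delta_n=k_J^{-2s}$. Then $\sqrt{\delta_n}$ is of the order of the sum of the two middle terms of (1.3).

Take a sample of Poisson size, and identify a function with its vector of values at the design points. Quadratic forms with zero diagonal are not biased by heteroscedastic noise; see, for example, [8]. The difficulty is that the leverages of an arbitrary design need not be small. We therefore pass the leverage at each level on to the next coarser level.

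Start with $W_J=I$. For $j=J,\dots,-1$, let $H_j$ be the orthogonal projection onto $W_j^{1/2}V_j$, and define
$$B_j=W_j^{1/2}(I-H_j)W_j^{1/2},\qquad W_{j-1}=W_j-\operatorname{diag}B_j,\qquad B=\sum_{j=-1}^JB_j .$$
Thus $(W_{j-1})_{ii}=(W_j)_{ii}(H_j)_{ii}\in[0,1]$ and $W_{-2}=0$.

LEMMA 2.2. (a) *The matrix $B$ has unit diagonal, $0\preceq B\preceq(J+2)I$, and $\|I-B\|_{HS}^2\lesssim k_J$.*

(b) *We have $f^TB_jf\le e_j(f)^2\operatorname{tr}W_j$, and $\operatorname{tr}W_{j-1}\le Dk_j$.*

(c) *The matrix $B_j$ is block diagonal over $\mathcal Q_j$, each block depending only on the points in its cube. The entries of $W_{j-1}$ sum to at most $D$ on each such cube. Furthermore $B_j\preceq(2D+2)\operatorname{diag}B_j$, so that $B\preceq(2D+2)I$.*

PROOF. The diagonals telescope to $I$, and $0\preceq B_j\preceq I$. The matrix $I-B$ is the sum of the off-diagonal parts of the $W_j^{1/2}H_jW_j^{1/2}$, whose Frobenius norms are at most $\sqrt{Dk_j}$. This proves (a). Part (b) follows because $f^TB_jf$ is the minimum over $h\in V_j$ of $(f-h)^TW_j(f-h)$, and $\operatorname{tr}H_j\le Dk_j$.

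The block structure follows by induction. Each block $H$ of $H_j$ has rank at most $D$, so at most $2D$ of its diagonal entries exceed $1/2$. Splitting off these coordinates of a vector $v$, we find
$$|(I-H)v|\le\Big(2\sum_{H_{ii}\le1/2}(1-H_{ii})v_i^2\Big)^{1/2}+\sum_{H_{ii}>1/2}|v_i|\sqrt{1-H_{ii}} .$$
The Cauchy–Schwarz inequality completes the proof of (c). □

Fix a center $\hat f$, bounded by $L$ and independent of the samples, and argue conditionally on it. Put $g=f-\hat f$ and
$$R=\frac1n\big(|Y-\hat f|^2-Y^TBY\big),\qquad b(h,h')=\frac1n\mathrm E\,h^TBh' . \tag{2.2}$$

PROPOSITION 2.1. *Let $\hat b\ge0$ be a statistic with $\Pr(b(f,f)>\hat b)\le\alpha/3$ on $\mathcal P$. For a sufficiently large constant $C$, the radius*
$$\hat r=\sqrt{(R+C\hat b+C\delta_n)_+}+C/\sqrt n$$
*covers with probability at least $1-\alpha$ on $\mathcal P$, and $\mathrm E\hat r\le\|g\|+O\big((\mathrm E\hat b+\delta_n)^{1/2}\big)$. If $s\ge1/4$, then $\hat b$ can be taken to be a constant multiple of $\delta_n$.*

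PROOF. If $s\ge1/4$, then Lemma 2.2(b) gives
$$b(f,f)\lesssim k_J^{-2s}+\frac1n\sum_{j<J}k_j^{1-2s}\lesssim k_J^{-2s}+\frac{\sqrt{k_J}}n\asymp\delta_n,$$
which is the last assertion. For any $s$, the variable $Z=R+f^TBf/n-\|g\|^2$ equals
$$\Big(\frac{|g|^2}n-\|g\|^2\Big)+\frac1n\varepsilon^T(I-B)\varepsilon+\frac2n\varepsilon^T(g-Bf).$$
Because $I-B$ has zero diagonal, only second moments of the errors enter, and
$$\mathrm EZ^2\lesssim\frac{\|g\|^2}n+\frac{\mathrm E(\|I-B\|_{HS}^2+|Bf|^2)}{n^2}\lesssim\frac{\|g\|^2}n+\delta_n^2 .$$
For $s\ge1/4$ the last step uses Lemma 2.2(a) and $\mathrm E|Bf|^2\le(J+2)nb(f,f)\lesssim k_J$. For $s<1/4$ it uses Lemma 2.2(c) and $\delta_n^2\gtrsim1/n$.

Apply Markov's inequality to $Z^2$ and to $f^TBf$. With probability at least $1-\alpha$ we obtain $\|g\|^2\le R+C\hat b+C\delta_n+C\|g\|/\sqrt n$, which implies $\|g\|\le\hat r$. The bound on the mean follows from $R\le\|g\|^2+|Z|$ and Jensen's inequality. □

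EXAMPLE 2.1 (Sobolev balls). For $s\ge1/4$ the proof used only the dimensions of the $V_j$ and the first part of (2.1). By Kashin's theorem ([7]; see [16] for general $d$), an $L_2$-Sobolev ball of order $\beta>d/2$ can be approximated uniformly within $O(k^{-\beta/d})$ by a $k$-dimensional space. For this supermodel we therefore obtain the radius $\|f-\hat f\|+O(n^{-2\beta/(4\beta+d)})$ of [14] without any assumption on $P$.

**3. Bounding the bias.** In this section and the next, $s<1/4$. The deterministic bound on $b(f,f)$ is then of order $n^{-2s}$, which is too large. We replace it by a bound in terms of linear functionals of $f$. Their squared norm is estimated by a product of two independent estimators, as in [1].

Let $\phi_l$ be the vector of basis functions of $V_l$ obtained by rescaling the monomials to each cube. If $h=c^T\phi_l$ and $c_Q$ is the part of $c$ belonging to $Q\in\mathcal Q_l$, then $\sup_Q|h|\asymp|c_Q|$.

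LEMMA 3.1. *Let $b$ be any symmetric nonnegative bilinear form with $b(h,h)\lesssim\|h\|_\infty^2$, and put $\theta_l=b(\phi_l,f)$ for $0\le l\le J$. Let $U_l,U_l'$ be independent unbiased estimators of $\theta_l$ with covariance matrix $\Sigma_l$. Suppose that $\|\Sigma_l\|_{HS}\le\kappa^2n^{-3/2}$ on $\mathcal P$, for a known $\kappa\ge1$. Then for every $\eta\in(0,1)$ there is a statistic $\hat b\ge0$ such that, on $\mathcal P$,*
$$\Pr(b(f,f)>\hat b)\le\eta,\qquad \mathrm E\hat b\lesssim\kappa\delta_n/\eta+\max_l|\theta_l|^{4s/(1+2s)} .$$

PROOF. Choose $f_l\in V_l$ with $\|f-f_l\|_\infty\lesssim k_l^{-s}$ and $f_{-1}=0$. The coefficient vector of $f_l-f_{l-1}$ has norm $O(k_l^{1/2-s})$. Hence, for $-1\le j\le J$,
$$b(f,f)\le b(f-f_j,f-f_j)+2b(f_j,f)\lesssim k_j^{-2s}+\sum_{l=0}^jk_l^{1/2-s}|\theta_l| . \tag{3.1}$$

Put $\tau=\kappa^2n^{-3/2}$. The variable $T_l=U_l^TU_l'$ has mean $x=|\theta_l|^2$ and variance at most $\tau^2+2\tau x$. The square of $\sqrt{(T_l)_+}-\sqrt x$ is at most $|T_l-x|$, and also at most $(T_l-x)^2/x$. Using the first bound if $x\le\tau$ and the second otherwise, we see that its mean is at most $3\tau$. Therefore
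$$\mathrm E\sum_{l=0}^Jk_l^{1/2-s}\Big|\sqrt{(T_l)_+}-|\theta_l|\Big|\lesssim k_J^{1/2-s}\sqrt\tau\asymp\kappa\delta_n .$$
By (3.1) and Markov's inequality,
$$\hat b=C\min_{-1\le j\le J}\Big(k_j^{-2s}+\sum_{l=0}^jk_l^{1/2-s}\sqrt{(T_l)_+}\Big)+C\kappa\delta_n/\eta$$
has the required coverage. To bound its mean, take the largest $j\le J$ with $k_j^{1/2+s}\max_l|\theta_l|\le1$, or $j=-1$ if there is none. □

THEOREM 3.1. *There is a radius that covers with probability at least $1-\alpha$ on $\mathcal P$ and satisfies, on every submodel with $t\le1/4$,*
$$\mathrm E\hat r\le\|g\|+O\big(n^{-s(1+2t)/(1+2s)}\big).$$

PROOF. We apply Lemma 3.1 to the form (2.2), which satisfies $b(h,h)\lesssim\|h\|^2$. We take $U_l=\phi_l^TBY/n$, and compute $U_l'$ in the same way from another sample.

Let $h=c^T\phi_l$. Then $B_jh=0$ for $j\ge l$, and $\sum_{j<l}\operatorname{diag}B_j=W_{l-1}$. By Lemma 2.2(c),
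$$\mathrm E\,h^TBh\lesssim\mathrm E\,h^TW_{l-1}h\lesssim\sum_{Q\in\mathcal Q_l}|c_Q|^2\min(1,nP(Q)). \tag{3.2}$$
Next we bound the variance of $h^TBY$. The errors contribute at most $\sigma^2\mathrm E|Bh|^2\lesssim\mathrm E\,h^TBh$. For $j<l$ the blocks $B_{j,Q}$ of $B_j$ are independent, by Poisson sampling. Also $f^TB_{j,Q}f\le2^dDe_j(f)^2$, since $j<J$. By the Cauchy–Schwarz inequality,
$$\operatorname{var}(h^TB_jf)\le\sum_Q\mathrm E(h^TB_{j,Q}f)^2\lesssim k_j^{-2s}\,\mathrm E\,h^TBh .$$
Summing standard deviations over $j$ gives $\operatorname{var}(h^TBY)\lesssim\mathrm E\,h^TBh$. By (3.2), $\Sigma_l$ is thus dominated by a diagonal matrix with entries $Cn^{-2}\min(1,nP(Q))$. Hence $\|\Sigma_l\|_{HS}\lesssim n^{-3/2}$, and $\kappa$ is a constant.

On the submodel, Lemma 2.2(b) gives $b(f,f)\lesssim\sum_j\min(1,k_j/n)k_j^{-2t}\lesssim n^{-2t}$. Together with (3.2) and the Cauchy–Schwarz inequality this yields
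$$|\theta_l|^2=\sup_{|c|=1}b(c^T\phi_l,f)^2\lesssim b(f,f)/n\lesssim n^{-1-2t}.$$
The theorem follows from Lemma 3.1 and Proposition 2.1. □

**4. The logarithmic factor.** To replace $n$ by $n\log n$ in Theorem 3.1, we imitate a sample that is $A$ times larger, with $A$ of order $\log n$. Extrapolation by this factor is known from the estimation of unseen species [12, 17]. It applies to terms that depend on a bounded number of points and on the absence of other points from a region, as in Clarkson and Shor [5]. We first build a quadratic form out of such terms.

4.1. *Contrasts.* Attach an independent uniform mark in $[0,1]$ to every design point. The marked points form a Poisson process with a nonatomic intensity $\mu$ of total mass $n$. Functions on $[0,1]^d$ ignore the mark.

The *cells* of level $0\le j\le J$ are the sets $Q\times[0,1]$ with $Q\in\mathcal Q_j$. Further levels are obtained by repeatedly bisecting the interval of marks, up to a level $J'$ with $2^{J'-J}\asymp n^4$. Thus $J'\lesssim\log n$. The parent of a cell $E$ is denoted by $E^+$.

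Let $v(x)\in\mathbb R^D$ be the vector of monomials at $x$. From a finite set $\xi$ of marked points, select repeatedly the point whose $v(x)$ is farthest from the span of the vectors already selected. Break ties by the marks, and stop when all distances vanish. This is the pivoting rule of [2]. The selected set $G(\xi)$ has at most $D$ points, and every $x\in\xi$ has a unique representation
$$v(x)=\sum_{y\in G(\xi)}c_yv(y),\qquad\text{where }\sum_y|c_y|\le2^D-1 . \tag{4.1}$$
Indeed, the $i$th selected vector has the largest absolute component in the $i$th Gram–Schmidt direction. Taking this component of the representation gives $|c_i|\le1+\sum_{i'>i}|c_{i'}|$.

For every cell $E$ other than the root, and every $x\in G(\xi\cap E)\setminus G(\xi\cap E^+)$, define the *contrast*
$$\Delta h=h(x)-\sum_{y\in G(\xi\cap E^+)}c_yh(y),$$
with the coefficients (4.1) for $\xi\cap E^+$. Its level is that of $E^+$. We also put $\Delta^{(2)}h=h(x)^2+\sum_yc_y^2h(y)^2$. The contrasts of $\xi$ have the following properties.

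(a) A contrast of level $j$ vanishes on $V_l$ for $l\le\min(j,J)$. If $j\le J$, then $|\Delta f|\le2^De_j(f)$.

(b) Each cell of level $j$ contains at most $2^dD$ contrasts of that level, and there are at most $2D|\xi|$ contrasts in all. To see the latter, note that $E$ yields a contrast only if both $E$ and one of its siblings are occupied. The tree of occupied cells has at most $2|\xi|$ such nodes.

(c) If $\xi_0$ is the set of points that share their cell of level $J'$ with another point, then
$$\sum_{x\in\xi}g(x)^2-4L^2(D+|\xi_0|)\le\sum_\Delta\Delta^{(2)}g\lesssim J'\sum_{x\in\xi}g(x)^2 .$$
For the first inequality, a point outside $\xi_0$ is selected in its smallest cell. Either it is selected in the root, or it is the point $x$ of some contrast. The second inequality follows from (b).

Put $F_E(\xi)=G(\xi\cap E)\cup G(\xi\cap E^+)$. Call a finite set $y$ a *basis* for $E$ if $F_E(y)=y$, and then put $\mathcal V_E(y)=\{x\notin y:F_E(y\cup\{x\})\ne y\}$. Deleting unselected points does not change a selection, and each step of a selection compares points one at a time. Hence, for $y\subset\xi$,
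$$F_E(\xi)=y\iff y\text{ is a basis and }\xi\cap\mathcal V_E(y)=\emptyset . \tag{4.2}$$

The number of bases $y\subset\xi$ with $|\xi\cap\mathcal V_E(y)|\le i$ is at most $3(i+2)^{2D}$. This follows by the sampling argument of [5]. Retain each point with probability $1/(i+2)$. The events that $F_E$ of the retained set equals $y$ are disjoint, and each has probability at least $(i+2)^{-2D}/3$.

4.2. *Extrapolation.* Put $p=2D+1$.

LEMMA 4.1. *For every integer $A\ge2$ there is a function $\psi$ on the nonnegative integers, vanishing beyond $CA$ and bounded by $e^{CA}$, whose mean $q(u)$ under the Poisson distribution with mean $u$ satisfies*
$$e^{-Au}\lesssim q(u)\lesssim(1+Au)^{-p},\qquad u\ge0 .$$
*The constants do not depend on $A$.*

PROOF. Let $m=4pA+1$ and $\Lambda=4pm$. With $T_m$ the Chebyshev polynomial, define
$$\tau(u)=\frac{T_m(1-2u/\Lambda)}{T_m(1+2/(A\Lambda))},\qquad\pi(u)=\frac{1-\tau(u)}{1+Au}.$$
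Since $\tau(-1/A)=1$, the function $\pi$ is a polynomial. The denominator of $\tau$ is at least $1+2m^2/(A\Lambda)\ge3$, so $|\tau|\le1/3$ on $[0,\Lambda]$. For $u>\Lambda$ we have $0\le-\tau(u)\le(4u/\Lambda)^m\le e^{u/p}$, because $m$ is odd. Hence $2/3\le1-\tau(u)\le2e^{u/p}$ for $u\ge0$, and $q(u)=e^{-u}\pi(u)^p$ satisfies both inequalities.

Let $\psi(i)$ be the $i$th derivative of $\pi^p$ at zero. Its Poisson mean is $q$, and it vanishes for $i>pm$. On the circle $|u|=\Lambda$ we have $|\pi|\le7^m$. For $i\le pm$, Cauchy's inequality therefore gives $|\psi(i)|\le i!\Lambda^{-i}7^{pm}\le7^{pm}$. □

THEOREM 4.1. *There is a radius that covers with probability at least $1-\alpha$ on $\mathcal P$ and satisfies, on every submodel with $t<1/4$,*
$$\mathrm E\hat r^2\lesssim\|g\|^2\log n+(n\log n)^{-2s(1+2t)/(1+2s)} .$$

PROOF. Fix an integer $2\le A\le\log n$, and put $N=nA$. For a function $\Psi$ of a contrast, let $\Psi_E(y)$ be its sum over the contrasts that $E$ yields for the set $y$ if $y$ is a basis, and zero otherwise. Define a positive measure on contrasts by
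$$\mathcal M\Psi=\frac1N\sum_E\sum_{r\le2D}\frac{A^r}{r!}\int\Psi_E(y)\,q\big(\mu(\mathcal V_E(y))\big)\,d\mu^r(y). \tag{4.3}$$

We use the Mecke formula [9]. For a Poisson process $\xi$ with intensity $\mu$, it states that the mean of $\sum_{y\subset\xi,|y|=r}\Phi(y,\xi\setminus y)$ is $\int\mathrm E\Phi(y,\xi)\,d\mu^r(y)/r!$. Let $\mathrm E_a$ refer to a process with intensity $a\mu$. By (4.2), $\mathrm E_a\sum_\Delta\Psi(\Delta)$ is the double sum in (4.3) with $A$ replaced by $a$ and $q(u)$ by $e^{-au}$. For $r\le2D$,
$$\int_0^\infty(wA)^re^{-wAu}e^{-w}\,dw\ge A^r(1+Au)^{-p}.$$
Lemma 4.1 therefore gives, for $\Psi\ge0$,
$$\mathrm E_A\sum_\Delta\Psi(\Delta)\lesssim N\mathcal M\Psi\lesssim\int_0^\infty\mathrm E_{wA}\sum_\Delta\Psi(\Delta)\,e^{-w}\,dw . \tag{4.4}$$

In this proof let $b(h,h')=\mathcal M(\Delta h\,\Delta h')$ and $\omega=\mathcal M(\Delta^{(2)}g)$. Since $\mathrm E_A|\xi_0|\le N^22^{J-J'}\lesssim1$, properties (b) and (c) and (4.4) show that
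$$b(h,h)\lesssim\|h\|_\infty^2,\qquad\|g\|^2\lesssim\omega+1/n,\qquad\omega\lesssim\|g\|^2\log n . \tag{4.5}$$

Next consider $\theta_l=b(\phi_l,f)$. By (a), only contrasts of levels $j<l$ contribute. For each coordinate $\phi$ of $\phi_l$, integrate $|\Delta\phi|$ with respect to $\mathcal M$ over the contrasts of level $j$. By (b) and (4.4), each of the resulting numbers is $O(1/N)$, and their sum is $O(\min(k_j,N)/N)$. On the submodel it follows that
$$|\theta_l|\lesssim\frac1N\sum_jk_j^{-t}\sqrt{\min(k_j,N)}\lesssim N^{-1/2-t}. \tag{4.6}$$

From the observed process $\xi$, which has intensity $\mu$, form
$$\hat{\mathcal M}\Psi=\frac1N\sum_E\sum_{y\subset\xi\text{ basis}}A^{|y|}\,\Psi_E(y)\,\psi(|\xi\cap\mathcal V_E(y)|).$$
By the Mecke formula this is unbiased for $\mathcal M\Psi$. Define
$$U_l=\hat{\mathcal M}(\Delta\phi_l\,\Delta Y),\qquad S=\hat{\mathcal M}\big(\Delta^{(2)}(Y-\hat f)-(\Delta Y)^2\big).$$
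The squares of the responses cancel in $S$. Thus $\mathrm EU_l=\theta_l$ and $\mathrm ES=\omega-b(f,f)$, and both integrands have bounded second moments given the design.

By Lemma 4.1 and the count of bases after (4.2), the terms with a given parent cell $E^+$ have total absolute weight at most $e^{CA}/n$. They vanish if the cell is empty. Their contribution to $U_l$ or $S$ therefore has mean square norm at most $e^{CA}n^{-2}\min(1,\mu(E^+))$. Cells of the same level contribute independently, and in $U_l$ they contribute to disjoint coordinates. Summing over the $O(\log n)$ levels with the Cauchy–Schwarz inequality, we obtain
$$\operatorname{var}S\le\kappa^2/n,\qquad\|\Sigma_l\|_{HS}\le\kappa^2n^{-3/2},\qquad\kappa=e^{CA}\log n .$$

Compute $U_l'$ from another sample, and let $\hat b$ be given by Lemma 3.1 with $\eta=\alpha2^{-A}$. By (4.5) and Chebyshev's inequality,
$$\hat r_A^2=C(S_++\hat b+\kappa\delta_n/\eta)$$
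is at least $\|g\|^2$ with probability at least $1-2\eta$. Hence $\hat r=\min_A\hat r_A$ covers with probability at least $1-\alpha$. By (4.5) and (4.6),
$$\mathrm E\hat r_A^2\lesssim\|g\|^2\log n+e^{CA}\delta_n\log n+(nA)^{-2s(1+2t)/(1+2s)} .$$
Because $t<1/4$, the middle term is negligible when $A$ is a sufficiently small multiple of $\log n$. □

4.3. *The adaptive ball.* We now allow any $s>0$. Let $\|\cdot\|_n$ be the empirical norm of a fresh sample of size $n$. For bounded $h$,
$$\mathrm E(\|h\|_n-\|h\|)^2\le\|h\|_\infty^2/n, \tag{4.7}$$
because $\|h\|^2$ times the left side is at most the variance of $\|h\|_n^2$.

THEOREM 4.2. *There is a ball $(\tilde f,\tilde r)$ that covers with probability at least $1-\alpha$ on $\mathcal P$, for every $n$, such that for all $\gamma\ge\beta$ and $M>0$,*
$$\sup_{\mathcal P(\gamma,M)}\mathrm E\tilde r\lesssim\rho_n(\gamma).$$
*For any independent center $\hat f$ bounded by $L$ there is a radius with the same coverage and $\mathrm E(\hat r\,|\hat f)\le\|f-\hat f\|+O(\rho_n(\gamma))$ on $\mathcal P(\gamma,M)$.*

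PROOF. Take $\tilde f$ from Lemma 2.1. If $s\ge1/4$, use Proposition 2.1. Otherwise take the smaller of the radii of Theorems 3.1 and 4.1, each with $\alpha/2$ in place of $\alpha$.

The first radius has mean $O(\rho_n(\gamma))$ if $t\ge1/4$, by Theorem 3.1 with $t=1/4$. The same holds if $t<1/4$ and $t/(1+2t)\le s(1+2t)/(1+2s)$. In the remaining case $n^{-t/(1+2t)}\sqrt{\log n}$ is of smaller order than the fourth term of (1.3), so the second radius has mean $O(\rho_n(\gamma))$.

For another center, halve $\alpha$ again and use $\hat r=\tilde r+\|\tilde f-\hat f\|_n+C/\sqrt n$. The claims follow from (4.7) and the triangle inequality. □

**5. Sets computed from the data.** Let $(\tilde f,\tilde r)$ be the ball of Theorem 4.2 at level $1-\alpha/2$, and define
$$\hat C=\{h\in H(\beta,L):\|h-\tilde f\|_n\le\tilde r+C/\sqrt n\}.$$
Diameters are taken in $L_2(P)$.

THEOREM 5.1. *For large $C$ we have $\Pr(f\in\hat C)\ge1-\alpha$ on $\mathcal P$. The diameter of $\hat C$ is of the order $\bar\rho_n(\gamma)$ in probability, uniformly on every $\mathcal P(\gamma,M)$.*

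PROOF. Coverage follows from (4.7). Put $\eta_n=n^{-s}+n^{-1/2}\log n$. For $r\ge\eta_n$ let $Z$ be the supremum of $|\|h\|_n^2-\|h\|^2|$ over $h\in H(\beta,2L)$ with $\|h\|\le r$. On this class,
$$\|h^2-h'^2\|_n\le2\sqrt{r^2+Z}\,\|h-h'\|_\infty .$$
The entropy of $H(\beta,2L)$ in the uniform norm is $O(u^{-1/s})$ at scale $u$ ([15], Theorem 2.7.1). Symmetrization and Dudley's bound, truncated at $u=n^{-s}$, give $\mathrm EZ\lesssim\eta_n\mathrm E\sqrt{r^2+Z}$. Hence $\mathrm EZ\lesssim r\eta_n$.

With probability $1-O(\eta_n/r)$ we thus have $Z\le3r^2/4$. By rescaling, every $h\in H(\beta,2L)$ then satisfies $\|h\|\le\max(r,2\|h\|_n)$. Apply this to differences of elements of $\hat C$, and note that $\rho_n(\gamma)+\eta_n\lesssim\bar\rho_n(\gamma)$. □

**6. Lower bounds.** All our lower bounds use responses with the two values $\pm\sigma$. A *configuration* is a finite set of sites $z\in[0,1/2]^d$ with intensities $\lambda_z\ge0$ and amplitudes $|a_z|\le1/2$. We always add the site $(1,\dots,1)$, with intensity $2n$ and amplitude zero. The configuration defines the law with $P\{z\}\propto\lambda_z$ and $\Pr(Y=\pm\sigma|X=z)=(1\pm a_z)/2$.

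Distances between sites are taken in the maximum norm. For a site of positive intensity, let $\ell_z\le1/2$ be at most its distance to the other such sites. Suppose that $|a_z|\le c\ell_z^\gamma$ for a small constant $c$. Then the law belongs to $\mathcal P(\gamma,M)$. Indeed, we may take $f=\sigma\sum_za_z\varphi((\cdot-z)/\ell_z)$, where $\varphi$ is smooth and supported in $(-1/2,1/2)^d$, with $\varphi(0)=1$; the summands have disjoint supports. Likewise the law belongs to $\mathcal P$ if $|a_z|\le c\ell_z^\beta$.

In the associated Poisson experiment one observes independent counts with means $\lambda_z(1\pm a_z)/2$.

LEMMA 6.1. *Let $\Pi_0,\Pi_1$ be sequences of priors on configurations with laws in $\mathcal P(\gamma,M)$ and $\mathcal P$, respectively. Suppose that their Poisson mixtures are eventually within total variation distance $(1-\alpha)/2$. Suppose also that under $\Pi_1$ there is a random set $I$ of sites with intensity $\lambda=o(n)$ and amplitudes $\epsilon\zeta_z$, where $\lambda\epsilon^2\le1$ and:*

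(a) *given $I$ and all other parameters, the $\zeta_z$ are independent fair signs;*

(b) *with probability tending to one, $\lambda|I|\gtrsim n$ and $\sum_z\lambda_z\lesssim n$.*

*Then there is $c>0$ such that every ball satisfying* (1.1) *has*
$$\liminf_{n\to\infty}\sup_{\mathcal P(\gamma,M)}\Pr(\hat r\ge c\epsilon)\ge(1-\alpha)/2 .$$

PROOF. With probability tending to one the Poisson experiment contains $n$ observations. We apply the procedure to $n$ of them, chosen at random.

Under $\Pi_1$, condition on everything except the signs. The two possible laws of the counts at $z\in I$ have Kullback–Leibler divergence at most $3\lambda\epsilon^2\le3$. Hence the smaller posterior probability $p_z$ of the two signs has mean at least $e^{-3}/4$. The $p_z$ are independent. Given the counts the signs are independent, and the sign of $\hat f(z)$ is wrong with probability at least $p_z$.

By two applications of Chebyshev's inequality, a fixed fraction of the signs is wrong with probability tending to one. Then $\|f-\hat f\|\ge c\epsilon$, by (b). Honesty forces $\hat r\ge c\epsilon$ with probability at least $1-\alpha-o(1)$ under $\Pi_1$, and the total variation bound transfers this to $\Pi_0$. □

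For the fourth term of (1.3) we show that many light sites with rough amplitudes can be imitated by heavier sites with smooth amplitudes. We use moment matching and its duality with polynomial approximation, as in [3, 17]. Here the moments of a whole block of sites must be matched jointly, because smoothness couples neighboring sites.

Let $\mathcal Z=\{0,1/K_0,\dots,(K_0-1)/K_0\}^d$ and $K=K_0^d$. A *block* is a vector $\theta=(\lambda_z,\lambda_za_z)_{z\in\mathcal Z}$, and its mass is $|\theta|_1=\sum_z\lambda_z$. For $z\in T\subset\mathcal Z$ let $\ell_T(z)$ be the distance from $z$ to $T\setminus\{z\}$, or $1$ if this set is empty. Given $a>0$, call $\theta$ *smooth* if $|a_z|\le a\ell_T(z)^\gamma$ on $T=\{z:\lambda_z>0\}$. Let $\theta^*$ be the random block with $\lambda_z=1/K$ and $a_z=\epsilon\zeta_z$, for independent fair signs.

LEMMA 6.2. *Let $\gamma<d/4$, $\epsilon^2\le Ka^2$ and $m\ge2$. There are distributions $\pi_0,\pi_1$ on blocks of mass at most $m^2$, with equal moments up to degree $m$ and mean mass at most $C_0=C_0(d,\gamma)$. The first is carried by smooth blocks. The second is a mixture of the law of $\theta^*$, with weight at least $1/C_0$, and a law on smooth blocks.*

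PROOF. Let $\mathcal S$ be the compact set of smooth blocks of mass at most $m^2$. We claim that for polynomials $G$ of degree at most $m$,
$$|\mathrm EG(\theta^*)|\le C_0\sup_{\theta\in\mathcal S}\frac{|G(\theta)|}{1+|\theta|_1}. \tag{6.1}$$
Granted this, the Hahn–Banach and Riesz theorems give a signed measure $\nu$ on $\mathcal S$ with $\int(1+|\theta|_1)\,d|\nu|\le C_0$ and $\int G\,d\nu=\mathrm EG(\theta^*)$ for all such $G$. The lemma follows by normalizing $\nu_+$ and $\operatorname{law}(\theta^*)+\nu_-$.

To prove (6.1), let the supremum be $1$, and write $G=\sum_rG_r$ with $G_r$ homogeneous of degree $r$. Then $|G_0|\le1$. If $\theta$ is smooth with mass $1$, the polynomial $(G(u\theta)-G(0))/u$ is bounded by $3$ on $[1,m^2]$. By Bernstein's inequality, a polynomial of degree at most $m$ that is bounded by $1$ on $[-1,1]$ is bounded at a complex point $w$ by
$$\max_\pm|w\pm\sqrt{w^2-1}|^m\le\exp\big(m\sqrt{2|w+1|}\big).$$
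After rescaling, our polynomial is thus bounded by $3e^{4r}$ on the circle $|u|=r^2$. Cauchy's inequality gives $|G_r(\theta)|\le C^rr^{-2r}$ for $r\ge1$.

Let $\tilde G_r$ be the symmetric multilinear form of $G_r$. Let $\mathbf e_z,\mathbf e_z'$ be the unit vectors for the coordinates $\lambda_z$ and $\lambda_za_z$. Given sites $z_1,\dots,z_r$, put $T=\{z_1,\dots,z_r\}$ and $a_i=a\ell_T(z_i)^\gamma$. If each $\theta_i$ is $\mathbf e_{z_i}$ or $\mathbf e_{z_i}\pm a_i\mathbf e'_{z_i}$, then the sum over any subset of the $\theta_i$ is smooth, with mass at most $r$. The polarization formula gives
$$|\tilde G_r(\theta_1,\dots,\theta_r)|\le\frac{2^rr^r}{r!}C^rr^{-2r}\le C_1^rr^{-2r}.$$
By taking half differences, the same bound holds if some of the $\theta_i$ equal $a_i\mathbf e'_{z_i}$.

Now let $z_1,\dots,z_r$ be independent and uniform on $\mathcal Z$. Then $G_r(\theta^*)$ is the mean, over the sites, of $\tilde G_r$ at the vectors $\mathbf e_{z_i}+\epsilon\zeta_{z_i}\mathbf e'_{z_i}$. Expand, and average over the signs. A term survives only if its primed arguments can be split into pairs with equal sites. Hence
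$$|\mathrm EG_r(\theta^*)|\le C_1^rr^{-2r}\sum_{\mathcal F}\mathrm E\prod_{\{i,i'\}\in\mathcal F}1\{z_i=z_{i'}\}\frac{\epsilon^2}{a^2}\ell_T(z_i)^{-2\gamma}, \tag{6.2}$$
where $\mathcal F$ runs over the families of disjoint pairs in $\{1,\dots,r\}$.

Fix a family of $w$ pairs. The ties have probability $K^{-w}$, which absorbs the factor $(\epsilon/a)^{2w}$. Condition on them and delete one index of each pair. The remaining sites are independent and uniform. Put $k(z,z')=|z-z'|_\infty^{-2\gamma}1\{z\ne z'\}$. Then $\ell_T(z_i)^{-2\gamma}\le1+\sum_{j\ne i}k(z_i,z_j)$, the sum running over the remaining indices. Because $4\gamma<d$, we also have $\max_z\mathrm Ek(z,z_1)^2\le C$.

Expanding the product of the $w$ sums gives at most $r^w$ terms. Each corresponds to a directed graph with at most $w$ edges and at most one edge leaving each vertex. Vertices with no incoming edge can be integrated out successively, at a constant cost per edge. What remains is a union of disjoint cycles. A cycle of length $h\ge2$ contributes the trace of the $h$th power of the kernel $k$, which is at most $(\mathrm Ek^2)^{h/2}$.

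Each expectation in (6.2) is therefore at most $(Cr)^w$. There are at most $r^{2w}/w!\le r^r/w!$ families of size $w$, so the sum in (6.2) is at most $r^re^{Cr}$. Thus $|\mathrm EG_r(\theta^*)|\le C_2^rr^{-r}$, and summing over $r$ proves (6.1). □

THEOREM 6.1. *For all $\gamma\ge\beta$ and $M>0$ there is $c>0$ such that every ball satisfying* (1.1) *has*
$$\liminf_{n\to\infty}\sup_{\mathcal P(\gamma,M)}\Pr(\hat r\ge c\rho_n(\gamma))\ge(1-\alpha)/2 .$$

PROOF. We apply Lemma 6.1 to each term of (1.3). For the first three terms the sites form a regular grid of $K$ points, and $\lambda=n/K$. The constant $c$ below is small.

*First term.* Take $K\asymp n^{1/(1+2t)}$ and $\epsilon=cK^{-t}$. Let $\Pi_0=\Pi_1$ give all sites intensity $\lambda$ and amplitudes $\epsilon\zeta_z$.

*Second term.* This is Ingster's construction [6]. Take $K\asymp n^{2/(1+4s)}$ and $\epsilon=cK^{-s}$. Let $\Pi_1$ be as before, and let $\Pi_0$ have zero amplitudes. The chi-square divergence is $\cosh(\lambda\epsilon^2)^K-1$, which is small because $K\lambda^2\epsilon^4\asymp c^4$.

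*Third term.* It matters only if $s<1/4$. Take $K\asymp n^{3/(2+4s)}$ and $\epsilon=cK^{-s}$, so that $\lambda\to0$. We add heavy sites, as in [4]. Independently, each site has intensity $1$ and amplitude $0$ with probability $\lambda$. Otherwise it belongs to $I$ and has intensity $\lambda$, with amplitude $0$ under $\Pi_0$ and $\epsilon\zeta_z$ under $\Pi_1$.

Given $r$ observations at a site of $I$, the chi-square divergence of their signs from uniform is $\sum_{i\ge1}\binom r{2i}\epsilon^{4i}\le2^r\epsilon^4$, and it is zero for $r<2$. The divergence for one site is therefore at most
$$\sum_{r\ge2}\frac{(\lambda^r/r!)^2}{\lambda e^{-1}/r!}\,2^r\epsilon^4\lesssim\lambda^3\epsilon^4 .$$
The total divergence is small because $K\lambda^3\epsilon^4\asymp c^4$. Condition (b) follows from the law of large numbers.

*Fourth term.* It matters only if $t<1/4$. Let $m=\lceil2\log n\rceil$. Choose $d$th powers $N\asymp nm$ and $K\asymp N^{2(t-s)/(1+2s)}$ with $K^{1+2s}\ge N^{2(t-s)}$. Put
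$$a=cN^{-t},\qquad\epsilon=c(NK)^{-s}\asymp(n\log n)^{-s(1+2t)/(1+2s)} .$$
Then $\epsilon^2\le Ka^2$. For $h=N^{-1/d}/4$, place $N$ translates of $h\mathcal Z$ in $[0,1/2]^d$, at mutual distance at least $h$. Under $\Pi_i$ draw the blocks independently from $\pi_i$ of Lemma 6.2, and divide their intensities by $20m$. The resulting laws belong to the required models, by the criterion at the start of this section.

Each block now has total intensity $\Lambda\le m/20$. Expand the probabilities of its counts as power series in the Poisson means, which are linear in $\theta$. The absolute values of the terms of degree $r$, summed over all outcomes, total $(2\Lambda)^r/r!$. The terms of degree at most $m$ have equal means under the two priors. So the total variation distance for one block is at most $\sum_{r>m}(e/10)^r\le e^{-m}$, and for all blocks it is at most $Ne^{-m}\to0$.

Let $I$ consist of the sites of the blocks drawn from the law of $\theta^*$. They have intensity $\lambda=1/(20mK)$. With probability tending to one there are at least $N/(2C_0)$ such blocks, so that $\lambda|I|\gtrsim n$. The total intensity has mean $O(n)$ and variance $O(nm)$. Thus Lemma 6.1 applies. □

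THEOREM 6.2. *Let $\hat C$ be a set of functions, computed from the data, with $\liminf_n\inf_{\mathcal P}\Pr(f\in\hat C)\ge1-\alpha$, where coverage is required for every version $f\in H(\beta,L)$ of the regression function. For all $\gamma\ge\beta$ and $M>0$ there is $c>0$ such that*
$$\liminf_{n\to\infty}\sup_{\mathcal P(\gamma,M)}\Pr(\operatorname{diam}\hat C\ge c\bar\rho_n(\gamma))>0 .$$

PROOF. In the first two constructions of the preceding proof, $P$ is fixed. Any point of $\hat C$, with the $L_2(P)$-diameter as radius, gives a ball that is honest for that design. This is all that Lemma 6.1 uses, so the first two terms of (1.4) follow.

For the third, take a regular grid of an even number $K\ge4n$ of points, with $K\asymp n$, and let $S$ be a uniformly chosen half of it. Let $X$ be uniform on $S$, and let $Y=\pm\sigma$ be fair and independent of $X$. This law belongs to $\mathcal P(\gamma,M)$. It also has a regression function $f_S\in H(\beta,L)$ that vanishes on $S$ and equals $cK^{-s}$ on the rest of the grid.

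Let $S'$ be a conditionally independent copy of $S$ given the data. By Jensen's inequality, $\hat C$ contains both $f_S$ and $f_{S'}$ with probability at least $(1-\alpha)^2-o(1)$. At most $K/4$ sites are observed, so $|S\setminus S'|$ is conditionally hypergeometric with mean at least $K/8$. It exceeds $K/16$ with probability tending to one, and then $\|f_S-f_{S'}\|\gtrsim n^{-s}$. □
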